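\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\be}{\beta}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calN}{\mathcal N}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\frakm}{\mathfrak m}
\newcommand{\step}[2]{\medskip\noindent\textsf{\underline{Step #1}: #2.}}

\begin{document}

\title[Trilinear averages in the zero curvature regime]{On the pointwise convergence of the trilinear averages in the zero curvature regime: the triple recurrence theorem}
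\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\vec\be=(\be_1,\be_2,\be_3)$ have pairwise distinct nonzero real entries, let $\vec f=(f_1,f_2,f_3)$ satisfy $|f_j|\le1$ and set
$$
\calA_R(\vec f)(x):=\frac1R\int_0^Rf_1(x+\be_1t)\,f_2(x+\be_2t)\,f_3(x+\be_3t)\,dt,\qquad x\in\R.
$$
We show that, outside a subset of $[0,1)$ of measure $\delta$, the sequence $(\calA_{2^{-\ell}}(\vec f)(x))_{\ell\ge0}$ makes at most $\delta^{-C}$ jumps of size $\delta$. As a consequence, Furstenberg's averages
$$
\frac1N\sum_{n=1}^Nf_1(T^ny)\,f_2(T^{2n}y)\,f_3(T^{3n}y)
$$
converge almost everywhere in every measure preserving system. This extends Bourgain's double recurrence theorem to three functions. (The convergence holds for $f_j\in L^{p_j}$ whenever $p_j>1$ and $\sum_j1/p_j<3/2$, and also for flows.)
\end{abstract}

\maketitle

\section{Introduction}

Let $\be_1,\be_2,\be_3$ be pairwise distinct nonzero real numbers, let $a_1,a_2,a_3$ be pairwise distinct nonzero integers, and write $\vec f=(f_1,f_2,f_3)$. We study two kinds of averages:
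\begin{itemize}
\item the \emph{zero curvature trilinear averages} on the line,
\begin{equation}\label{line}
\calA_R(\vec f)(x):=\frac1R\int_0^R\prod_{j=1}^3f_j(x+\be_jt)\,dt;
\end{equation}
\item their \emph{ergodic counterparts} on a probability space $(Y,\frakm)$, for a measurable measure preserving flow $(U^t)_{t\in\R}$ or an invertible measure preserving map $T$,
\begin{equation}\label{erg}
M_R(\vec f)(y):=\frac1R\int_0^R\prod_{j=1}^3f_j(U^{\be_jt}y)\,dt,\qquad
S_N(\vec f)(y):=\frac1N\sum_{n=1}^N\prod_{j=1}^3f_j(T^{a_jn}y).
\end{equation}
\end{itemize}

In the notation of Hu and Lie \cite{HL25}, the averages \eqref{line} underlie the maximal operator $\mathcal M_{3,\vec\alpha,\vec\be}$ with $\vec\alpha=(1,1,1)$. This is the fully resonant case. It has linear and quadratic modulation symmetries, so the smoothing inequalities of the curved theory fail for it. Our goal is to control the oscillation of these averages in $R$ at almost every point.

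\subsection{Statement of the main results}

\begin{thm}[Triple recurrence]\label{thm1}
For all $f_1,f_2,f_3\in L^\infty(Y)$, the averages $M_R(\vec f)$ and $S_N(\vec f)$ converge almost everywhere as $R,N\to\infty$.
\end{thm}

We deduce this from a quantitative estimate on the line. For a sequence $(z_\ell)$, let $\calN_\delta((z_\ell))$ be the supremum of all $n$ for which there are indices $\ell_1<\ell_1'\le\ell_2<\ell_2'\le\dots\le\ell_n<\ell_n'$ with $|z_{\ell_k}-z_{\ell_k'}|>\delta$ for every $k$.

\begin{thm}[Jump inequality]\label{thm2}
There is $C=C(\vec\be)$ such that, for all measurable $f_j:\R\to[-1,1]$ and all $0<\delta\le\frac12$,
$$
\left|\left\{x\in[0,1):\ \calN_\delta\big((\calA_{2^{-\ell}}(\vec f)(x))_{\ell\ge0}\big)>\delta^{-C}\right\}\right|\le\delta.
$$
\end{thm}

Lacey's maximal theorem then carries the convergence into the quasi-Banach regime.

\begin{cor}\label{cor}
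Theorem \ref{thm1} remains true for $f_j\in L^{p_j}(Y)$ with $1<p_j\le\infty$ and $\sum_{j=1}^3\frac1{p_j}<\frac32$.
\end{cor}

\begin{rem}
No assumption is made on the system. We do not treat four or more functions, or three general commuting transformations; see Remark \ref{limit}.
\end{rem}

\subsection{A brief historical background and motivation}

The averages $S_N$ and their $n$-linear versions come from Furstenberg's proof of Szemer\'edi's theorem \cite{Fu}. They converge in norm for every $n$ by Host and Kra \cite{HK} and Ziegler \cite{Zi}, and Tao \cite{Tao} extended this to commuting transformations. The pointwise theory has developed alongside that of the operators in \cite{HL25}, and it depends on the degree of multilinearity.

\smallskip
\underline{\textsf{Case 1}: $n=1$.} This is Birkhoff's theorem.

\smallskip
\underline{\textsf{Case 2}: $n=2$.} Convergence for bounded functions is Bourgain's double recurrence theorem \cite{Bo}. Lacey \cite{La} proved the maximal inequality for $1/p_1+1/p_2<3/2$. Demeter \cite{De} gave a time-frequency proof of Bourgain's theorem, and Do, Oberlin and Palsson \cite{DOP} obtained variational estimates.

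\smallskip
\underline{\textsf{Case 3}: $n\ge3$.} Here the answer depends on the curvature.
\begin{itemize}
\item With \emph{non-zero curvature}, smoothing inequalities are available. Hu and Lie \cite{HL23,HL25} bounded the trilinear Hilbert transform and the $n$-linear maximal operator. Guo, Li and Zhan \cite{GLZ} treated the $n$-linear Hilbert transform with integer exponents, and disproved the range conjectured in \cite{HL23,HL25}. Pointwise convergence along polynomials of distinct degrees was proved in \cite{KMPWW}, following the bilinear work \cite{KMT}.
\item A \emph{hybrid} trilinear Hilbert transform is studied in \cite{BBL}.
\item With \emph{zero curvature}, maximal inequalities \cite{DTT} and norm-variation estimates \cite{DST} are known, and the trilinear Hilbert transform with slopes $1,2,3$ was recently bounded on $L^3\times L^3\times L^3$ \cite{OAI}. Pointwise convergence was known under extra assumptions on the system: for instance for $K$-systems \cite{DL}, for certain weakly mixing systems \cite{As} and for distal systems \cite{HSY}. The general case of three functions is the triple recurrence problem, listed as Problem 7 in \cite{FK}. To our knowledge it has remained open.
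\end{itemize}

\subsection{General philosophy and structure of the paper}

One can approximate $f_1$ by a few \emph{dual functions} so that, at each scale, the error in \eqref{line} is small outside a set of density $\ep$. The number of dual functions does not depend on $\ep$. Decompositions of this kind are familiar from the norm theory \cite{Tao,Wa}. The difficulty is that the exceptional sets of different scales might together cover everything. We exclude this with two ingredients.
\begin{itemize}
\item When $f_1$ is a dual function, \eqref{line} is a mean of bilinear averages. Outside a set of measure $\ep$, a bilinear average changes at only $(\log\frac1\ep)^C$ scales, and these scales are locally constant in $x$. The proof uses Chang's lemma \cite{Ch}, in the spirit of \cite{CS,KM}. It follows that exceptional sets with a large union must be dense inside product sets, once the problem is lifted to $\R^3$.
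\item Choose $r$ factors at random in each coordinate, giving $r^3$ product sets. An entropy argument shows that all of them together change at roughly $r^2$ scales. So they cannot each have an exceptional scale of their own. This count is modelled on the Katz--Trevisan bound for locally decodable codes \cite{KT}. It is implemented through weak regularity \cite{FrK}, in its entropy and boosting forms \cite{Tao2,TTV}.
\end{itemize}

Section \ref{sec2} proves Theorem \ref{thm2}. The two ingredients are Propositions \ref{bil} and \ref{cube}, and they are combined in Subsection \ref{secdual}. Section \ref{sec3} deduces Theorem \ref{thm1} and Corollary \ref{cor}.

\section{The jump inequality}\label{sec2}

\subsection{Preliminaries}

Fix $f_1,f_2,f_3$ as in Theorem \ref{thm2} and an integer $L$. Unless stated otherwise, a \emph{dyadic interval} is a dyadic subinterval of $[0,1)$ of length $2^{-\ell}$ with $0\le\ell\le L$, and $\ell$ is its \emph{level}. No estimate will depend on $L$.

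The constants $C,c>0$ and those implicit in $\lesssim$ depend only on $\vec\be$ and may change from line to line. The parameter $K$ is always larger than a suitable such constant, so constant factors can be absorbed in powers of $K$.

A \emph{tree} with top $I_*$ is a family of dyadic subintervals of $I_*$ which, with any $I$, contains all dyadic intervals between $I$ and $I_*$. A family $\calF$ is \emph{$K$-Carleson} if $\sum_{I\in\calF,\,I\subset J}|I|\le K|J|$ for every dyadic $J$. Let $\hat I$ be the closed interval concentric with $I$ of length $C_0|I|$, where $C_0=10(1+\max_j|\be_j|)$.

For bounded $g$ and $x,z\in\R$ put
$$
A_Ig(x):=\calA_{|I|}(g,f_2,f_3)(x),\qquad
D_z(y):=\prod_{j=2}^3f_j\Big(z+\frac{\be_j}{\be_1}(y-z)\Big),\qquad
A_I^*g(x):=\sup_{W\subset\hat I}\frac{\left|\int_WgD_x\right|}{|\be_1||I|},
$$
where $W$ runs over intervals. For $x\in3I$ and every interval $J\subset[-2|I|,2|I|]$,
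\begin{equation}\label{window}
\frac1{|I|}\left|\int_Jg(x+\be_1t)f_2(x+\be_2t)f_3(x+\be_3t)\,dt\right|\le A_I^*g(x).
\end{equation}
We call $g$ \emph{$(\delta,\ep)$-negligible on $I$} if $|\{x\in3I:A_I^*g(x)>\delta\}|\le\ep|I|$.

Suppose that a measurable set $H$ lies in an arbitrary interval $J$ with $|J|\ge|I_*|$ and $|H|\ge\ep^2|J|$. Then we call $D_H:=\frac1{|H|}\int_HD_z\,dz$ an \emph{$\ep$-dual function for $I_*$}. The main work is the following estimate.

\begin{prop}\label{main}
There is $c_0>0$ with the following property. Let $0<\ep<\frac12$, $K\ge\log\frac1\ep$ and $\frac1K\le\delta\le1$. Let $g=\sum_{m=1}^K\theta_mD_{H_m}$, where $|\theta_m|\le1$ and each $D_{H_m}$ is an $\ep$-dual function for $I_*$.
\begin{enumerate}
\item[(a)] There is a set $E$ with $|E|\le K^C\ep|I_*|$ such that
$$
\int_{I_*\setminus E}\calN_\delta\big((A_Ig(x))_{x\in I\subset I_*}\big)\,dx\le K^C|I_*|.
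$$
\item[(b)] If $g$ is $(\delta,\ep)$-negligible on every interval of a tree $\calT$ with top $I_*$, then
$$
\Big|\bigcup_{I\in\calT}\{x\in I:|A_Ig(x)|>5\delta\}\Big|\le K^C\ep^{c_0}|I_*|.
$$
\end{enumerate}
\end{prop}

We shall twice use a \emph{greedy procedure} of the following type. It goes through the levels in increasing order and makes finitely many \emph{moves} at each. A move is attached to a dyadic interval $I'$ of the current level. It changes a function only on an interval $W\subset\hat I'$, its \emph{window}.

Call $I$ a \emph{boundary interval} if $\hat I$ contains an endpoint of the window of a move with $|I'|\ge|I|$. A move creates $O(1)$ boundary intervals at each level from its own onwards, so
\begin{equation}\label{bdry}
\sum_{I\text{ boundary}}|I|\lesssim\sum_{\text{moves}}|I'|.
\end{equation}
Let $I$ belong to a tree with top $I_*$ that contains no boundary interval. By the definition:
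\begin{equation}\label{frozen}
\begin{gathered}
\text{a move with }|I'|\ge|I|\text{ whose window meets }\hat I\\
\text{has }|I'|>|I_*|,\text{ and its window contains }\hat I_*.
\end{gathered}
\end{equation}

\subsection{Treatment of the bilinear averages}

Put
$$
B_I(u,v)(x):=\frac1{|I|}\int_0^{|I|}u(x+\be_2t)\,v(x+\be_3t)\,dt.
$$

\begin{prop}\label{bil}
Let $|u|,|v|\le1$, $0<\ep<\frac12$, $K\ge\log\frac1\ep$ and $\frac1K\le\delta\le1$. There are a $K^C$-Carleson family $\calS$ and a set $E$ with $|E|\le\ep$ such that
$$
|B_I(u,v)(x)-B_{I'}(u,v)(x)|\le\delta
$$
whenever $x\in I\subset I'$, $x\notin E$, and no $S\in\calS$ satisfies $I\subset S\subsetneq I'$.
\end{prop}

The point is that the Carleson constant is only polylogarithmic in $1/\ep$.

\begin{proof}
\step{I}{Reduction to exceptional sets at single scales}
It suffices to find a $K^C$-Carleson family $\calS\ni[0,1)$ and sets $E_I\subset I$ with $|E_I|\le\ep|I|$ such that
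\begin{equation}\label{weak}
|B_I(u,v)-B_S(u,v)|\le\delta\quad\text{on }I\setminus(E_I\cup E_S),
\end{equation}
where $S$ is the smallest member of $\calS$ containing $I$.

Indeed, apply this with $\delta_j=2^{-j-3}\delta$, $\ep_j=\ep(2^jK)^{-C'}$ and $K_j=2^jK^2$ for $j\ge0$, where $C'$ is large. Call the resulting objects $\calS_j$ and $E^j_I$. Choose $j_*$ with $(L+1)\ep_{j_*}\le\ep/2$. Let $E$ be the union of all the sets $E_I^{j_*}$ and of all $E^j_S\cup E_S^{j+1}$ with $j\geq0$ and $S\in\calS_j\cup\calS_{j+1}$. Then $|E|\le\ep$.

Let $x\in I\setminus E$, and let $S_j$ be the smallest member of $\calS_j$ containing $I$. If $S_{j+1}\subset S_j$, then \eqref{weak} for $\calS_j$ applies to the pair $(S_{j+1},S_j)$. Otherwise \eqref{weak} for $\calS_{j+1}$ applies to $(S_j,S_{j+1})$. In both cases the two averages differ at $x$ by at most $\delta_j$. The averages for $I$ and $S_{j_*}$ differ by at most $\delta_{j_*}$. Hence those for $I$ and $S_0$ differ by at most $\delta/2$, and we may take $\calS=\calS_0$.

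To prove \eqref{weak} it is enough to do the following. We find disjoint dyadic \emph{leaves} of total length at most $\frac12$. We then construct $\calS$ and $E_I$ among the intervals not contained in a leaf, in such a way that every point lies in at most $K^C$ members of $\calS$. Repeating the construction inside each leaf, after rescaling, gives a $K^C$-Carleson family.

\step{II}{Regularization}
Replace the weight $\one_{[0,1]}(t/|I|)$ in $B_I$ by $\phi(t/|I|)$. Here $\phi\ge0$ is smooth and supported in $[0,1]$, with
$$
\int\phi=1,\qquad\|\phi-\one_{[0,1]}\|_1\le\delta/10,\qquad|\hat\phi(\lambda)|\lesssim\min(|\lambda|^{-1},\delta^{-2}|\lambda|^{-3}).
$$
This changes $B_I(u,v)$ by at most $\delta/10$, and we keep the same notation.

Let $\kappa=c\delta^3$ and $d=\lceil C\kappa^{-2}\log\frac2\ep\rceil$. The \emph{span} of reals $\gamma_i$ is the set of sums $\sum n_i\gamma_i$ with $n_i\in\{0,\pm1\}$. Call $\Lambda\subset\Z$ \emph{small} if it lies within distance $e^d$ of the span of $d$ reals. A small set has at most $e^{Cd}$ elements.

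On $\hat I$ we use Fourier series and normalized $L^2$ norms, and $\Pi_\Lambda$ is the projection to the frequencies in $\Lambda$. Call $w$ \emph{regular on $I$} if $\|w\|_2\le2$ and $\|\Pi_\Lambda w\|_2\le\kappa$ for every small $\Lambda$.

We claim that if $w$ is regular on $I$ and $\|w'\|_2\le3$, then $|B_I(w,w')|\le\delta/20$ outside a subset of $I$ of measure $\ep|I|/2$. The same holds for $B_I(w',w)$, by the same proof.

Let $|h|=\one_G/|G|$, where $G\subset I$ and $|G|\ge\ep|I|/2$. Put $\tilde h(\zeta)=\int h(x)e^{2\pi i\zeta x/|\hat I|}dx$. Then
$$
\Big|\int hB_I(w,w')\Big|\le\sum_{\xi,\eta\in\Z}|\hat w(\xi)|\,|\widehat{w'}(\eta)|\,|\tilde h(\xi+\eta)|\,\Big|\hat\phi\Big(\frac{\be_2\xi+\be_3\eta}{C_0}\Big)\Big|.
$$
By Schur's test, the terms with $|\tilde h(\xi+\eta)|<\kappa$ or $|\be_2\xi+\be_3\eta|>1/\kappa$ contribute $O(\delta^{-2}\kappa)$.

Chang's lemma \cite{Ch} states the following: if $\|h\|_1\le1$ and $\|h\|_\infty\le P$ on the circle, then the frequencies at which $|\hat h|\ge\kappa$ lie in the span of $O(\kappa^{-2}\log 2P)$ integers. (This weighted form follows from Rudin's inequality by the usual proof.) In the remaining terms, $\xi$ is within $O(1/\kappa)$ of $\frac{\be_3}{\be_3-\be_2}(\xi+\eta)$. So $\xi$ lies in a fixed small set, and these terms also contribute $O(\delta^{-2}\kappa)$. This proves the claim.

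Now write $u=u^s+u^r$, starting with $u^s=0$, and run a greedy procedure. Whenever $u^r$ is not regular on an interval $I$ of the current level, make a move with window $\hat I$:
\begin{itemize}
\item if $\|u^r\|_2>2$, reset $u^s=0$ on $\hat I$;
\item otherwise, transfer an offending projection $\Pi_\Lambda u^r$ from $u^r$ to $u^s$.
\end{itemize}
Each move lowers the integral of $|u^r|^2$ over $[-C_0,C_0]$ by at least $\kappa^2|\hat I|$. Hence $\sum_{\text{moves}}|I|\lesssim\kappa^{-2}$. Do the same for $v$.

For each $I$, take the decompositions reached at the end of its level. Since $B_I(u,v)-B_I(u^s,v^s)=B_I(u^r,v)+B_I(u^s,v^r)$, the claim gives a set $E_I$ of measure at most $\ep|I|$ with
\begin{equation}\label{model}
|B_I(u,v)-B_I(u^s,v^s)|\le\delta/10\quad\text{on }I\setminus E_I.
\end{equation}

Let the leaves be the maximal dyadic intervals contained in the set where
$$
\sum_{\text{moves}}\one_{\hat I'}+\sum_{I'\text{ boundary}}\one_{I'}>n_0:=C\kappa^{-2}.
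$$
By \eqref{bdry}, their total length is at most $\frac12$.

\step{III}{The critical levels}
The intervals that are neither boundary intervals nor contained in a leaf split into maximal trees. Each point lies in at most $n_0+1$ of their tops. Fix such a tree, with top $I_*$.

By \eqref{frozen}, $u^s$ and $v^s$ agree on $\hat I$ with two exponential sums that are the same for all $I$ in the tree. Each comes from at most $n_0$ projections. Hence
$$
B_I(u^s,v^s)(x)=\sum_\lambda z_\lambda(x)\,\hat\phi(|I|\lambda),\qquad\sum_\lambda|z_\lambda(x)|\le e^{Cd}.
$$
Every $\lambda$ here is within $O(e^d/|I_*|)$ of the span $\Gamma$ of $D\le2n_0d$ real numbers.

Let $P=e^{C'd}$ with $C'$ large. Call a level $\ell$ \emph{critical} if $2^{-\ell}\ge P^{-2}|I_*|$, or if $2^{-\ell}|\gamma|\in[P^{-1},P]$ for some $\gamma\in\Gamma$. Along a run of non-critical levels, each $\hat\phi(2^{-\ell}\lambda)$ stays within $O(1/P)$ of $0$ or stays within $O(1/P)$ of $1$. So $B_I(u^s,v^s)(x)$ varies by at most $\delta/10$ along the run.

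Suppose $\Gamma$ contains $k$ nonzero elements, each more than twice as large as the next in absolute value. Their subset sums are distinct, so $2^k\le(2k+1)^D$ and $k\lesssim D\log D$. Therefore the tree has $O(D\log D\log P)\le K^C$ critical levels.

Let $\calS$ consist of $[0,1)$, the boundary intervals, the intervals at the critical levels of each tree, and the children of all these. Every point lies in at most $K^C$ members that are not contained in a leaf. Now \eqref{weak} follows from \eqref{model}.
\end{proof}

\subsection{Treatment of the weighted cubes}

Let $X_1,X_2,X_3$ be independent and uniform in $[0,1)$. Put $X_0=\omega+c_1X_1+c_2X_2+c_3X_3$, with fixed reals $\omega$ and $c_j$. For $0\le\ell\le L$, let $Q_\ell$ be the dyadic cube in $\R^4$ of side $2^{-\ell}$ that contains $X=(X_0,\dots,X_3)$.

For $j=1,2,3$, let $F_j:\R^4\to[-1,1]$ be measurable and independent of $x_j$. For a cube $Q=I_0\times\dots\times I_3$ put
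$$
A_Q(x_1,x_2,x_3):=\frac1{|I_0|}\int_{I_0}F_1F_2F_3\,dx_0.
$$

Let $\rho=(\rho_1,\rho_2,\rho_3)$ be random probability densities on $[0,1)$, independent of each other and of $X$, with $\E\rho_j(x)=1$ for all $x$. Say that $\rho_j$ is \emph{stable at $Q$} if its mean over every dyadic interval between $I_j$ and $[0,1)$ lies in $[\frac12,2]$. Let $\PP_{Q,\rho}$ be the probability measure on $Q$ with density proportional to $\rho_1(x_1)\rho_2(x_2)\rho_3(x_3)$.

\begin{prop}\label{cube}
Let $\delta,\eta,|c_j|\in[\frac1K,1]$ and $\ep>0$. Let $\calQ$ be a family of dyadic cubes such that, for each $Q\in\calQ$, the set
$$
E_Q:=\{x\in I_1\times I_2\times I_3:|A_Q(x)|>\delta\}
$$
has density at most $\ep$ on every line parallel to a coordinate axis. Call $\rho$ \emph{bad} if there is $\ell$ such that $Q_\ell\in\calQ$, all $\rho_j$ are stable at $Q_\ell$, and $\PP_{Q_\ell,\rho}(|A_{Q_\ell}|>3\delta)\ge\eta$. Then
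$$
\PP(\rho\text{ is bad})\le K^C\ep^{1/8}+3\ep^{20}\,\E\#\{\ell:Q_\ell\in\calQ\}.
$$
\end{prop}

\begin{proof}
We may assume $\ep^{1/8}\le\eta/8$. Put $r=\lfloor\ep^{-1/4}\rfloor$ and $n=\lfloor\sqrt r\rfloor$. Take $r$ independent copies of each $\rho_j$. The $r^3$ resulting triples are the \emph{grid points}. Until Step V the copies are fixed, and expectations are taken in $X$.

\step{I}{A statistic that depends on few values}
Round each $F_j$ towards zero to a multiple of $\delta/100$. Let $p=\lceil C\delta^{-2}\log(2/\eta)\rceil$. Draw $x_0^1,\dots,x_0^p,x_1,x_2,x_3$ independently from the marginals of $\PP_{Q,\rho}$, and put
$$
\Psi(Q,\rho):=\PP\Big(\Big|\frac1p\sum_{i=1}^p(F_1F_2F_3)(x_0^i,x_1,x_2,x_3)\Big|>2\delta\Big),
$$
using the rounded functions. By Hoeffding's inequality,
\begin{equation}\label{psi}
\PP_{Q,\rho}(|A_Q|>3\delta)-\frac\eta{10}\le\Psi(Q,\rho)\le\PP_{Q,\rho}(E_Q)+\frac\eta{10}.
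\end{equation}
From now on $F_j$ denotes the rounded function. Let $\kappa=\eta/(300p)$.

\step{II}{Faces and their predictors}
A \emph{face} is a set $e\subset\{0,1,2,3\}$ with $1\le|e|\le3$ and $e\ne\{1,2,3\}$, together with a choice of one copy of $\rho_j$ for each $j\in e\setminus\{0\}$. There are only $3r^2$ faces with $|e|=3$.

For each face fix a three-element set $e^*\supset e$. At level $\ell$ the face \emph{observes} the projection of $Q_\ell$ to the coordinates in $e^*$. Any three coordinates of $X$ determine the fourth, by an affine formula whose linear coefficients are at most $K$.

The face is \emph{working} at level $\ell$ if its observed cube lies inside the range of $X_{e^*}$ and its densities are stable at $Q_\ell$. In that case $X_{e^*}$ is conditionally uniform on the observed cube.

A \emph{label} is a function of $x_e$ with values in a finite set. It has $s$ \emph{bits} if this set has at most $2^s$ elements. Each face keeps a list $b$ of labels, initially empty. It also keeps a \emph{predictor} $q_{x_e}$, which is a probability distribution on the possible values of $b$. At each level where it is working, the face does two things.

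\smallskip
\emph{It receives labels.} A face $e=\{0,1,2,3\}\setminus\{j\}$ receives $F_j$ at its first working level. Smaller faces receive the labels sent to them, as described below. A label is received as soon as every value of $X$ compatible with the recipient's observed cube lies over the cube that the sender was observing. The predictor is then extended to the new label by an independent uniform distribution.

\smallskip
\emph{It corrects its predictor.} A \emph{test} is a function $\varphi(b,\alpha)\in[0,1]$. Here $\alpha$ consists of one label with $s_{|e|}$ bits on each subset of $e$ of size $|e|-1$, and there is no $\alpha$ when $|e|=1$. Suppose some test satisfies
\begin{equation}\label{test}
\E\Big[\varphi(b(x_e),\alpha(x_e))-\sum_{b'}q_{x_e}(b')\varphi(b',\alpha(x_e))\Big]>\kappa,
\end{equation}
with $x_e$ distributed on the projection of $Q_\ell$ according to the densities of the face. The face then multiplies $q_{x_e}(b')$ by $\exp(\kappa\varphi(b',\alpha(x_e)))$ and renormalizes. It sends the labels in $\alpha$ to the corresponding smaller faces with the same densities. It repeats this until no test satisfies \eqref{test}, except that a face with $|e|=3$ stops for good after $n$ corrections.

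\smallskip
At each level the larger faces act first. We take
$$
s_3=3p\lceil\log_2(201/\delta)\rceil\le K^C,\qquad s_2=(3p+3)\cdot2ns_3\le K^Cn.
$$
Two features of the construction matter. The state of a face is a function of the cube it observes. Its predictor depends on $x_e$ only through the labels that it has sent.

\step{III}{The number of active levels}
For a given face consider the nonnegative quantity
$$
\E\Big[-\log q_{X_e}(b(X_e))\prod_{j\in e\setminus\{0\}}\rho_j(X_j)\Big],
$$
which is zero at the start. On a cube observed while the face is working, the mean of the weight $\prod\rho_j$ is between $\frac14$ and $4$. Receiving $s$ bits on such a cube raises the quantity by at most $4s$ times the probability of the cube.

In a correction, Hoeffding's lemma bounds the logarithm of the normalizing factor by $\kappa\sum_{b'}q(b')\varphi(b',\alpha)+\kappa^2/8$. By \eqref{test}, a correction therefore lowers the quantity by at least $\kappa^2/8$ times the probability of the cube. Hence, for every face,
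\begin{equation}\label{budget}
\E\#\{\text{corrections}\}\le32\kappa^{-2}\,\E\#\{\text{bits received}\}.
\end{equation}

So each face with $|e|=3$ makes at most $K^C$ corrections on average, and it reaches $n$ corrections with probability at most $K^C/n$. Sum \eqref{budget} over the faces of size $3$, then $2$, then $1$. The expected total number of corrections is at most $K^Cr^2n$.

Call a level \emph{active} if at this level a correction is made, a label is received, a label is in transit, or some observed cube is not inside its range. \emph{In transit} means that the label has been sent and the geometric condition for receiving it does not yet hold.

A label is in transit at level $\ell$ only if the sender's three coordinates of $X$ are within $O(K2^{-\ell})$ of the boundary of the cube it was observing. Given that cube, this happens at $O(\log K)$ levels on average. The same bound applies to the levels where an observed cube is not inside its range. Therefore
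\begin{equation}\label{active}
\E\#\{\text{active levels}\}\le K^Cr^2n.
\end{equation}

\step{IV}{The statistic between active levels}
Fix a grid point $\rho$ whose three faces of size $3$ never reach $n$ corrections. Let $\ell$ be an inactive level at which $\rho$ is stable. Then every face of $\rho$ has received all labels sent to it, and none of its tests satisfies \eqref{test}. Passing from $\varphi$ to $1-\varphi$, we see that the left side of \eqref{test} is at most $\kappa$ in absolute value.

We claim that $\Psi(Q_\ell,\rho)$ is within $\eta/20$ of a number that depends only on the predictors.

First, $\Psi$ is the mean of a $[0,1]$-valued function of the $3p$ values $F_j(x_0^i,\cdot)$. Replace these, one at a time, by independent samples from their predictors. Consider for instance $F_1(x_0^i,x_2,x_3)$. Fix the other variables and the randomness used in earlier samples. Each of the other $3p-1$ values, replaced or not, then depends on a proper subset of $\{x_0^i,x_2,x_3\}$. So the function being averaged is a test for this face, and the replacement costs at most $\kappa$.

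We now have the mean of a $[0,1]$-valued function of the labels sent by the three large faces. These sit on $3p+3$ pairs of variables, with at most $2ns_3$ bits on each pair. Replace them, one pair at a time, by samples from the relevant marginal of the predictor of that pair. Once the other variables and the earlier randomness are fixed, the values attached to any other pair depend on at most one of the two variables. These values have at most $s_2$ bits in total. So we again have a test, and each replacement costs at most $\kappa$.

What remains is a function of labels of the $p+3$ single variables. Replace these in the same way. The total error is at most $(7p+6)\kappa\le\eta/20$, and the result depends only on the predictors. This proves the claim.

Split the levels into \emph{runs}: the maximal intervals of inactive levels, and the single active levels. The predictors do not change within a run. So $\Psi(Q_\ell,\rho)$ varies by at most $\eta/10$ over the levels of a run at which $\rho$ is stable.

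\step{V}{Counting the bad grid points}
Call a grid point \emph{suspicious at $Q$} if it is stable at $Q$ and $\PP_{Q,\rho}(E_Q)\ge\eta/4$. Let $\rho$ be as in Step IV, and suppose it is bad at some level of a run. It is stable at all earlier levels. By \eqref{psi} and Step IV, it is suspicious at the \emph{first} cube of that run which belongs to $\calQ$. This cube is the same for all grid points.

Now use the randomness of the copies. Fix $Q\in\calQ$ and two of the three densities. The third has expectation $1$ at every point, and $E_Q$ has density at most $\ep$ on lines. So the triple is suspicious at $Q$ with probability at most $8\ep/\eta$.

Let $m=160$. Among any $m^3$ grid points there are $m$ that use different copies of the same $\rho_j$. Given the copies of the other two densities, these $m$ points are independent. So $Q$ has $m^3$ or more suspicious grid points with probability at most $3(8r^3\ep/\eta)^m\le3\ep^{20}$.

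If this happens for no $Q_\ell\in\calQ$, each run accounts for at most $m^3$ bad grid points. Every grid point has the law of $\rho$. By \eqref{active},
$$
\PP(\rho\text{ is bad})\le\frac{K^Cr^2n}{r^3}+\frac{K^C}n+3\ep^{20}\,\E\#\{\ell:Q_\ell\in\calQ\}.
$$
Since $n\approx\sqrt r\approx\ep^{-1/8}$, the proposition follows.
\end{proof}

\subsection{Treatment of the dual functions: proof of Proposition \ref{main}}\label{secdual}

By rescaling we take $I_*=[0,1)$. We may assume $\ep\le K^{-C}$ for any fixed $C$, since otherwise both assertions are trivial. Write $\mu_m=\one_{H_m}/|H_m|$, with $H_m\subset J_m$ as in the definition of a dual function. Thus $|J_m|\ge1$ and $\mu_m\le\ep^{-2}/|J_m|$. We also write $\mu_m$ for the measure with this density.

\step{I}{Reduction to bilinear averages, and part (a)}
Put
$$
u_s(y)=f_2(y)f_2\big(y-(1-\tfrac{\be_2}{\be_1})s\big),\qquad v_s(y)=f_3(y)f_3\big(y-(1-\tfrac{\be_3}{\be_1})s\big).
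$$
Substituting the definition of $D_z$ gives
\begin{equation}\label{mean}
A_I(D_{H_m})(x)=\int B_I(u_{x-z},v_{x-z})(x)\,d\mu_m(z).
\end{equation}
For each $s$, Proposition \ref{bil} gives a $K^C$-Carleson family $\calS_s$ and a set $E_s$, with accuracy $K^{-5}$ and $|E_s|\le\ep^4$. Translation is continuous in $L^1_{\rm loc}$ and there are finitely many levels, so we may take these objects piecewise constant in $s$.

We have $\int_0^1\mu_m\{z:x\in E_{x-z}\}\,dx\lesssim\ep^2$. So outside a set $E$ of measure at most $K^C\ep^2$, all the masses $\mu_m\{z:x\in E_{x-z}\}$ are at most $K^{-5}$. For $x\in I\subset I'$ with $x\notin E$, \eqref{mean} gives
\begin{equation}\label{osc}
|A_Ig(x)-A_{I'}g(x)|\le K^{-3}+2\sum_m\mu_m\{z:x-z\in S(I,I')\},
\end{equation}
where
$$
S(I,I'):=\{s:\ I\subset S\subsetneq I'\text{ for some }S\in\calS_s\}.
$$

Next, let $\calF_s$ be any $K^C$-Carleson families, measurable in $s$. We claim that
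\begin{equation}\label{count}
\iint\sum_{I\in\calF_s}\one_{3I}(s+z)\,d\mu_m(z)\,ds\le K^{C'}.
\end{equation}
Put $\psi_s(x)=\mu_m(x-s)\one_{[-1,2]}(x)$ and $q=1+1/\log\frac1\ep$. By the Carleson condition and the Hardy--Littlewood maximal theorem,
$$
\sum_{I\in\calF_s}\int_{3I}\psi_s\lesssim K^C(q-1)^{-1}\|\psi_s\|_q.
$$
The function $\psi_s$ vanishes unless $s$ lies in an interval of length $O(|J_m|)$. By H\"older's inequality,
$$
\int\|\psi_s\|_q\,ds\lesssim|J_m|^{1-1/q}\|\mu_m\|_q\le\ep^{-2(1-1/q)}\lesssim1.
$$
This proves \eqref{count}.

For $x\notin E$, each $\delta$-jump makes the sum in \eqref{osc} at least $\delta/4$. Part (a) therefore follows from \eqref{count} with $\calF_s=\calS_s$.

\step{II}{Selection of the exceptional sets}
We turn to (b). Define
$$
w(I):=\sum_m\frac1{|J_m|}\int_{[0,1)-J_m}\#\{S\in\calS_s:S\supset I\}\,ds.
$$
This increases as $I$ shrinks, and $\int_0^1\max_{I\ni x}w(I)\,dx\le K^C$. The sum in \eqref{osc} is at most $\ep^{-2}(w(I)-w(I'))$.

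Remove from $\calT$ the intervals with $w(I)>\ep^{-2}$. They cover a set of measure at most $K^C\ep^2$. Also discard $E$, and the set of measure at most $\ep$ where $|A_{[0,1)}g|>\delta$. Let $\tau$ be the measure of the remaining points $x$ for which $|A_Ig(x)|>5\delta$ for some $I\in\calT$ containing $x$. We must show that $\tau\le K^C\ep^{c_0}$.

For $k\ge0$, let $\calB_k$ consist of $[0,1)$ and those $I\in\calT$ at which $\lfloor w/(2^k\ep^3)\rfloor$ is larger than at the parent of $I$. Let $I^{(k)}$ be the smallest member of $\calB_k$ containing $I$. These intervals have three properties:
\begin{itemize}
\item $w(I)-w(I^{(0)})<\ep^3$;
\item $I^{(k)}=[0,1)$ for $k\ge10K$;
\item $I^{(k+1)}$ is either $I^{(k)}$ or the next larger member of $\calB_k$.
\end{itemize}

Let $x$ and $I$ be as in the definition of $\tau$. By \eqref{osc}, $|A_{I^{(0)}}g(x)|\ge\frac92\delta$. So there is $k\le 10K$ with
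$$
|A_{I^{(k)}}g(x)|>4\delta\qquad\text{and}\qquad|A_{I^{(k)}}g(x)-A_{I^{(k+1)}}g(x)|\gtrsim K^{-2}.
$$
By \eqref{osc} again, one of the masses on its right side is at least $K^{-4}$ for this pair.

Pigeonhole in $k$ and $m$, and write $\calB=\calB_k$, $\mu=\mu_m$ and $J=J_m$. For $I\in\calB$ other than $[0,1)$, let $I^+$ be the next larger member of $\calB$ and put $S_I=S(I,I^+)$. We obtain pairwise disjoint sets $G_I\subset I$, $I\in\calB$, of total measure at least $\tau K^{-3}$, such that
\begin{equation}\label{heavy}
|A_Ig(x)|>4\delta\quad\text{and}\quad\mu\{z:x-z\in S_I\}\ge K^{-4}\qquad\text{for }x\in G_I.
\end{equation}
Note that $\sum_{I\in\calB}|I|\lesssim\ep^{-5}$. For each $s$ the family $\{I\in\calB:s\in S_I\}$ is $K^C$-Carleson, because the ranges between $I$ and $I^+$ are disjoint along any nested sequence of intervals. Let $G_\ell$ be the union of the $G_I$ with $I$ of level $\ell$.

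\step{III}{Almost invariance of the exceptional sets}
Let $\lambda\approx K^{-3}$ be a power of $2$. Draw $Z$ from $\mu$, and let $W$ be a uniformly placed interval of length $\lambda2^{-\ell}$ containing $Z$. Given $W$, the law of $Z$ is the normalized restriction $\mu_W$ of $\mu$ to $W$. Draw $Z'$ from $\mu_W$, independently of $Z$ given $W$.

Let $\nu_\ell$ be the law of $Z'-Z$. Then $\hat\nu_\ell=\E|\hat\mu_W|^2\in[0,1]$. Put $p_W(s)=\mu_W(G_\ell-s)$. Let $e_W(s)$ be $1$ if $s+W$ meets some $I\in\calB$ of level $\ell$ with $s\in S_I$, and $0$ otherwise. Since $\E\mu_W=\mu$, \eqref{heavy} and Plancherel's theorem give
$$
K^{-4}|G_\ell|\le\E\int p_We_W\,ds,\qquad\E\int p_W^2\,ds=\int|\widehat{\one_{G_\ell}}|^2\,\hat\nu_\ell.
$$
If $s+W$ meets $I$, then $s+W\subset3I$. So \eqref{count} gives $\sum_\ell\E\int e_W\,ds\le K^C$. By Cauchy--Schwarz,
$$
\sum_\ell\int|\widehat{\one_{G_\ell}}|^2\,\hat\nu_\ell\ge\tau^2K^{-C}.
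$$
Since $\sum_\ell|G_\ell|\le1$, H\"older's inequality yields
\begin{equation}\label{three}
\sum_\ell\int|\widehat{\one_{G_\ell}}|^2\,\hat\nu_\ell^{\,3}\ge\tau^6K^{-C}.
\end{equation}

\step{IV}{Lifting to cubes}
For $x\in\R^3$ let $\pi(x)=x_1+x_2+x_3$ and $\sigma(x)=\sum_jx_j/\be_j$. Put $\tilde f_1=g/K$, $\tilde f_2=f_2$, $\tilde f_3=f_3$ and
$$
F_j(x_0,x):=\tilde f_j\big(\pi(x)+\be_j(x_0-\sigma(x))\big).
$$
Then $|F_j|\le1$ and $F_j$ does not depend on $x_j$. For a box $Q=I_0\times\dots\times I_3$,
\begin{equation}\label{lift}
KA_Q(x)=\frac1{|I_0|}\int_{I_0-\sigma(x)}g(\pi(x)+\be_1t)\,f_2(\pi(x)+\be_2t)\,f_3(\pi(x)+\be_3t)\,dt.
\end{equation}

Take the following independent random objects:
\begin{itemize}
\item a point $X$ uniform in $[-2,1)\times[0,1)^2$, so that $\pi(X)$ has density $\frac13$ on $[0,1)$;
\item three samples $Z_1,Z_2,Z_3$ from $\mu$;
\item four dyadic grids on $\R$, each translated by a uniform element of $[0,1)$.
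\end{itemize}
Let $I_0^\ell$ be the interval of length $2^{-\ell}$ in the zeroth grid that contains $\sigma(X)$. For $j=1,2,3$, let $I_j^\ell$ be the interval of length $\lambda2^{-\ell}$ in the $j$th grid that contains $X_j$. Put $Q_\ell=\prod_{j=0}^3I_j^\ell$ and $\mathsf a_j=Z_j-X_j$.

Let $X^\ell$ be drawn from $I_1^\ell\times I_2^\ell\times I_3^\ell$ with density proportional to $\prod_j\mu(x_j+\mathsf a_j)$. The interval $W_j^\ell=I_j^\ell+\mathsf a_j$ is uniformly placed around $Z_j$, independently of $X$. So the differences $X_j^\ell-X_j$ have law $\nu_\ell$, and they are independent of each other and of $X$. Thus \eqref{three} says that
$$
\sum_\ell\PP\big(\pi(X)\in G_\ell,\ \pi(X^\ell)\in G_\ell\big)\ge\tau^6K^{-C}.
$$

Let $\lambda'=\lambda\sum_j|\be_j|^{-1}$. With probability $\lambda'$, independently of the event above, the distance from $\sigma(X)$ to the left endpoint of $I_0^\ell$ lies between $\lambda'2^{-\ell}$ and $2\lambda'2^{-\ell}$. In that case $\sigma$ maps $I_1^\ell\times I_2^\ell\times I_3^\ell$ into $I_0^\ell$. Moreover, on this box \eqref{lift} differs from $\calA_{2^{-\ell}}(g,f_2,f_3)(\pi(x))$ by at most $6\lambda'K\le\delta$.

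Let $\calQ$ be the family of boxes $Q$ formed from the grids, at any level, such that $\sigma$ maps $I_1\times I_2\times I_3$ into $I_0$ and $\pi(I_1\times I_2\times I_3)$ meets an interval of $\calB$ of that level. By \eqref{window}, \eqref{lift} and the hypothesis in (b), for $Q\in\calQ$ the set $\{K|A_Q|>\delta\}$ has density at most $\ep/\lambda$ on every line parallel to an axis.

The sets $G_\ell$ are disjoint. Using the first part of \eqref{heavy}, we conclude the following for some $\eta\ge\tau^6K^{-C}$. With probability at least $\eta$, there is $\ell$ such that
\begin{equation}\label{planted}
\pi(X)\in G_\ell,\qquad Q_\ell\in\calQ,\qquad\PP\big(K|A_{Q_\ell}(X^\ell)|>3\delta\ \big|\ Q_\ell,\mathsf a\big)\ge\eta.
\end{equation}

\step{V}{Stability, and the end of the proof}
Let $h(\ell)=\E\log\big(\mu(W_1^\ell)/|W_1^\ell|\big)$. By Jensen's inequality, $h$ is nondecreasing and $h\ge-\log(3|J|)$. Also $h\le-\log(\ep^2|J|)$. So the levels split into $O(K/\eta)$ ranges $[\ell_0,\ell_1]$ on each of which $h(\ell_1)-h(\ell_0)\le c\eta$.

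For such a range, let $\rho_j$ be the function $\mu(\cdot+\mathsf a_j)$ on $I_j^{\ell_0}$, normalized to have mean $1$. Let $\Lambda_\ell$ be its mean over $I_j^\ell$. If $X_j$ were uniform in $I_j^{\ell_0}$ and independent of $\rho_j$, then $\Lambda_\ell$ would be a martingale starting at $1$. Under that law,
$$
\E[\Lambda_{\ell_1}\log\Lambda_{\ell_1}-\Lambda_{\ell_1}+1]=h(\ell_1)-h(\ell_0),
$$
and the actual law has density $\Lambda_\ell$ with respect to it at level $\ell$. Outside $[\frac12,2]$ we have $\Lambda\log\Lambda-\Lambda+1\gtrsim\Lambda$. By optional stopping, the actual probability that $\Lambda_\ell$ leaves $[\frac12,2]$ within the range is $O(c\eta)$.

This event depends only on $Z_j$ and the intervals $W_j^\ell$, so it is independent of $X$. The level in \eqref{planted} is a function of $X$. Hence, if $c$ is small, there is one range for which the following event has probability $\gtrsim\eta^2/K$:
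\begin{quote}
for some $\ell\in[\ell_0,\ell_1]$ we have $Q_\ell\in\calQ$, all $\rho_j$ are stable at $Q_\ell$, and $\PP_{Q_\ell,\rho}(K|A_{Q_\ell}|>3\delta)\ge\eta$.
\end{quote}

Fix the grids. At the cost of a constant factor, take $X$ uniform on the union of the boxes of level $\ell_0$ that meet $[-2,1)\times[0,1)^2$, and condition on one of these boxes. Then the $\rho_j$ are independent, and $\E\rho_j(x)=1$ for every $x$.

The joint law of $(X,\rho)$ has density $\prod_j\rho_j(X_j)$ with respect to the product of its marginals. The event that $\ell$ is the first level with the displayed properties is determined by $\rho$ and $I_1^\ell\times I_2^\ell\times I_3^\ell$. On that box the density has mean at most $8$, by stability. So, losing a factor $8$, we may take $X$ and $\rho$ independent.

After rescaling, this is the setting of Proposition \ref{cube}, with $c_j=\lambda/\be_j$. The parameters $\delta$, $\ep$ and $K$ there are replaced by $\delta/K$, $\ep/\lambda$ and $(K/\eta)^C$. The number of $\ell$ with $Q_\ell\in\calQ$ is at most $\sum_{I\in\calB}\one_{3I}(\pi(X))$, whose mean over all the boxes is $O(\ep^{-5})$. We obtain
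$$
\frac{\eta^2}K\lesssim\Big(\frac K\eta\Big)^C\Big(\frac\ep\lambda\Big)^{1/8}+\Big(\frac\ep\lambda\Big)^{20}\ep^{-5}.
$$
Since $\eta\ge\tau^6K^{-C}$ and $\lambda\approx K^{-3}$, this gives $\tau\le K^C\ep^{c_0}$ for some $c_0>0$. \hfill\qedsymbol

\subsection{The general input: proof of Theorem \ref{thm2}}

It suffices to treat small $\delta$ and levels $\ell\le L$. Put $\delta_i=2^{-i}\delta$ and $\ep_i=\delta_i^{C_1}$ for $i\ge0$. The large constant $C_1$ is chosen below, and $\delta$ is small in terms of it.

\step{I}{Approximation by dual functions}
For each $i$ run the following greedy procedure, starting from $g=0$. Make a move at $I$ whenever $f_1-g$ is not $(\delta_i,\ep_i)$-negligible on $I$ and at most $\delta_i^{-4}$ earlier windows meet $\hat I$.

Each move will change $g$ by at most $1$, so $|f_1-g|\le1+\delta_i^{-4}$ on $\hat I$. We may therefore round the endpoints of the intervals in the definition of $A_I^*$ to a mesh of size $c\delta_i^5|I|$. By pigeonholing, we find one interval $W\subset\hat I$, one sign, and a set $H\subset3I$ with $|H|\gtrsim\delta_i^{10}\ep_i|I|$ such that
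$$
\pm\int_W(f_1-g)D_z\gtrsim\delta_i|I|\qquad\text{for all }z\in H.
$$
The move adds $\pm c\delta_i\one_WD_H$ to $g$. It lowers the integral of $(f_1-g)^2$ over $[-C_0,C_0]$ by $\gtrsim\delta_i^2|I|$. Hence
\begin{equation}\label{moves}
\sum_{\text{moves}}|I|\lesssim\delta_i^{-2}.
\end{equation}

Let $g_{i,\ell}$ be the function reached at the end of level $\ell$. Let $\Omega_i$ be the set where $\sum_{\text{moves}}\one_{3\hat I}>\delta_i^{-4}$, so that $|\Omega_i|\lesssim\delta_i^2$. If $I$ has level $\ell$ and $I\not\subset\Omega_i$, then at most $\delta_i^{-4}$ windows of level at most $\ell$ meet $\hat I$. So $f_1-g_{i,\ell}$ is $(\delta_i,\ep_i)$-negligible on $I$.

\step{II}{Comparison of successive approximations}
Consider the intervals not contained in $\Omega_i\cup\Omega_{i+1}$. On each of them, $g_{i+1,\ell}-g_{i,\ell}$ is $(2\delta_i,2\ep_i)$-negligible.

By \eqref{bdry} and \eqref{moves}, the boundary intervals of the two procedures have total length $O(\delta_i^{-2})$. The other intervals split into maximal trees whose tops have total length $O(\delta_i^{-2})$.

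Fix one of these trees. By \eqref{frozen}, there is a single function $g$ that agrees with $g_{i+1,\ell}-g_{i,\ell}$ on $\hat I$ for all $I$ in the tree. It has the form required in Proposition \ref{main}, with $\ep=2\ep_i$ and $K=\lceil\delta_i^{-5}\rceil$. Part (b) of that proposition shows that
$$
|A_I(g_{i+1,\ell}-g_{i,\ell})(x)|\le10\delta_i\qquad\text{for all }I\ni x,
$$
outside a set of measure $O(\delta_i^2+\delta_i^{-2}\ep_i+\delta_i^{-C}\ep_i^{c_0})$. We choose $C_1$ so large that this is $O(\delta_i^2)$.

If $i$ is so large that $(L+1)\ep_i\le\delta^2$, then $|A_I(f_1-g_{i,\ell})(x)|\le\delta_i$ for all $I\ni x$, outside a set of measure $O(\delta^2)$. Summing over $i$, we find that outside a set of measure $O(\delta^2)$,
\begin{equation}\label{close}
|A_If_1(x)-A_Ig_{0,\ell}(x)|\le21\delta\qquad\text{for all }I\ni x.
\end{equation}

\step{III}{Counting the jumps}
Form the maximal trees for the procedure with $i=0$ alone, and let $x\notin\Omega_0$. A jump of the sequence $A_Ig_{0,\ell}(x)$ either takes place inside one tree or involves a boundary interval containing $x$. Each boundary interval is involved in at most two jumps.

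Apply Proposition \ref{main}(a) on each tree. Outside a set of measure $O(\delta^2)$, the number of $\delta$-jumps of this sequence has integral at most $\delta^{-C}$. By \eqref{close} and Chebyshev's inequality, the sequence $A_If_1(x)$ has at most $\delta^{-C-2}$ jumps of size $43\delta$, outside a set of measure $O(\delta^2)$. Renaming $\delta$ and letting $L\to\infty$ proves Theorem \ref{thm2}. \hfill\qedsymbol

\begin{rem}\label{limit}
Translation invariance enters through Proposition \ref{bil}, which is why general commuting transformations are not covered. For four functions, the same scheme would need a trilinear version of that proposition with a subpolynomial Carleson constant. The connection between higher order dual functions and locally decodable codes \cite{BL} suggests that a polylogarithmic constant is not available there.
\end{rem}

\section{The ergodic averages}\label{sec3}

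\noindent\textit{Proof of Theorem \ref{thm1} and Corollary \ref{cor} for flows.}
First let the $f_j$ be real with $|f_j|\le1$. For $\theta>0$, $L\ge1$ and $y\in Y$, put $f_j^y(x)=f_j(U^{\theta2^Lx}y)$. Then
$$
\calA_{2^{-\ell}}(\vec f^{\,y})(x)=M_{\theta2^{L-\ell}}(\vec f)(U^{\theta2^Lx}y).
$$
Apply Theorem \ref{thm2}, integrate in $y$ and let $L\to\infty$. This gives
$$
\frakm\big\{y:\calN_\delta\big((M_{\theta2^k}(\vec f)(y))_{k\ge0}\big)>\delta^{-C}\big\}\le\delta.
$$
Since $\calN_{\delta'}\le\calN_\delta$ for $\delta\le\delta'$, all jump counts are finite almost everywhere. So $M_{\theta2^k}(\vec f)$ converges almost everywhere as $k\to\infty$.

The limit does not depend on $\theta$, because $M_R(\vec f)$ converges in $L^2$. To see this, write $t=n+s$ with $s\in[0,1)$. Apply Tao's norm convergence theorem \cite{Tao} to the commuting maps $U^{\be_j}$ and the functions $f_j\circ U^{\be_js}$, and integrate in $s$.

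Finally, $|M_R-M_{R'}|\le2(1-R/R')$ for $R\le R'$. Using all rational $\theta\in[1,2)$, we obtain convergence as $R\to\infty$. General bounded functions follow by multilinearity.

Lacey's theorem \cite{La} bounds the bilinear maximal function with distinct nonzero slopes from $L^{p}\times L^{q}$ to $L^r$ for $p,q>1$ and $1/r=1/p+1/q<3/2$. Estimate any one of the three functions by its supremum, and interpolate between the three resulting bounds. This shows that $\sup_R|\calA_R|$ is bounded in the range of Corollary \ref{cor}. Calder\'on's transference principle \cite{Ca} gives the same bound for $\sup_R|M_R|$. Approximation by bounded functions completes the proof. \hfill\qedsymbol

\medskip
\noindent\textit{Proof of Theorem \ref{thm1} and Corollary \ref{cor} for transformations.}
Replacing $T$ by a power, we may assume $\gcd(a_1,a_2,a_3)=1$. On $Y\times[0,1)$ consider the suspension flow
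$$
U^t(y,s)=(T^{\lfloor s+t\rfloor}y,\{s+t\}).
$$
Take $\be_j=a_j$ and $\tilde f_j(y,s)=f_j(y)\one_{|s-1/2|<\eta}$, where $\eta>0$ is small in terms of the $a_j$.

Let $|s-\frac12|<\eta/2$. The product $\prod_j\tilde f_j(U^{a_jt}(y,s))$ vanishes unless every $a_jt$ is within $2\eta$ of an integer. By B\'ezout's identity, this forces $t=n+t'$ with $n\in\Z$ and $|t'|\lesssim\eta$. For such $t$ the product equals
$$
\prod_jf_j(T^{a_jn}y)\prod_j\one_{|s+a_jt'-1/2|<\eta}.
$$
Therefore
$$
(N+\tfrac12)\,M_{N+1/2}(\tilde f_1,\tilde f_2,\tilde f_3)(y,s)=c(s)\,N\,S_N(\vec f)(y)+c'(s)\prod_jf_j(y),
$$
where $c(s)>0$ and $c'(s)$ do not depend on $N$ or $y$. The result for flows and Fubini's theorem now show that $S_N(\vec f)$ converges almost everywhere. \hfill\qedsymbol

\end{document}
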